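\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{reftheorem}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lines}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\flags}{\mathcal{S}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\sign}{sign}

\title[Linearly Growing Free-by-Cyclic Groups]{The Quasi-isometry Classification of Linearly Growing Free-by-Cyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the mapping tori of linearly growing automorphisms of free groups up to quasi-isometry. Two such groups are quasi-isometric if and only if there is a bounded family of linear maps between their flats that is compatible with their line patterns. We give an algorithm that decides whether such a family exists.
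\end{abstract}
\maketitle

\section{Introduction}

Let $\phi$ be an automorphism of a finitely generated free group $F$, and let $G_\phi=F\rtimes_\phi\Z$ be its mapping torus. We call $\phi$ \emph{linearly growing} if it has infinite order in $\Out(F)$ and, for each $g\in F$, the cyclically reduced length of $\phi^n(g)$ is $O(n)$. If $\phi$ has finite order in $\Out(F)$ then $G_\phi$ is virtually $F\times\Z$, and Macura \cite{Mac02} showed that the degree of polynomial growth is a quasi-isometry invariant of $G_\phi$. Linear growth is therefore the first case in which there is a classification problem.

\begin{question}\label{q:tori}
Let $\phi$ and $\phi'$ be linearly growing automorphisms of free groups, whose ranks may differ. When are $G_\phi$ and $G_{\phi'}$ quasi-isometric?
\end{question}

A finite index subgroup of $G_\phi$ is assembled from \emph{blocks} $F_v\times\langle t_v\rangle$, with $F_v$ free, glued along \emph{flats} $\Z^2$. We call a group of this form a \emph{block group}; see Definition~\ref{def:block}. The flats adjacent to a block project to a \emph{line pattern} in $F_v$, the set of axes of the conjugates of finitely many words. So Question~\ref{q:tori} involves a question about free groups.

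\begin{question}\label{q:patterns}
When is there a quasi-isometry of free groups that carries one given line pattern to another?
\end{question}

Cashen and Macura \cite{CM11} posed Question~\ref{q:patterns} as a step towards Question~\ref{q:tori}, and answered it for rigid patterns. They cite a sequel on mapping tori as being in preparation. To our knowledge it has not appeared, and Question~\ref{q:tori} has remained open.

It is useful to look first at the geometric case. If $\phi$ is induced by a multitwist of a surface then $G_\phi$ is the fundamental group of a graph manifold. These were classified by Behrstock and Neumann.

\begin{reftheorem}[\cite{BN08}]
Two graph manifold groups are quasi-isometric if and only if their Bass--Serre trees are isomorphic, where each vertex is colored according to whether its Seifert piece meets the boundary of the manifold.
\end{reftheorem}

In particular, the exponents of the twists do not matter. Three new things happen for free groups.

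First, the line patterns are arbitrary. One pattern can have free factors, rigid pieces and surface pieces all at once.

Second, three or more blocks can share a flat. A quasi-isometry is then affine on that flat, so the factors by which it stretches the fibers $\langle t_v\rangle$ of these blocks determine one another. Stretching can accumulate along the Bass--Serre tree, and has to be kept bounded.

Third, a line in a rigid piece cannot be stretched at will, and this fixes the scale of the fibers in the \emph{neighboring} blocks. For example, let $\phi_k$ be the automorphism of $\langle a,b,x_1,x_2,x_3\rangle$ that fixes $a$ and $b$ and sends
\[x_1\mapsto x_1a^{k_1},\qquad x_2\mapsto x_2b^{k_2},\qquad x_3\mapsto x_3[a,b]^{k_3},\]
with all $k_i\neq0$. We will see that the unordered pair $\{|k_1/k_3|,|k_2/k_3|\}$ is a complete quasi-isometry invariant for the mapping tori in this family.

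Our main result says that there are no further obstructions. A \emph{flat map} is a linear isomorphism from a flat of one group to a flat of the other that respects the fiber directions. For each adjacent block it specifies a stretch factor $\lambda$ for the fiber and a map on one line of the pattern. A \emph{matching} is a nonempty set of flat maps such that, for each pair of blocks and each $\lambda$, the specified maps on lines can be assembled into pattern preserving quasi-isometries. It is \emph{bounded} if the numbers $|\lambda|^{\pm1}$ are bounded. The precise definitions are in Section~\ref{sec:matchings}.

\begin{maintheorem}
For block groups $G$ and $G'$ the following are equivalent:
\begin{enumerate}
\item $G$ and $G'$ are quasi-isometric.
\item There is a bounded matching from $G$ to $G'$.
\end{enumerate}
Whether these conditions hold can be decided from the block decompositions. In particular, there is an algorithm that takes two linearly growing automorphisms of free groups and decides whether their mapping tori are quasi-isometric.
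\end{maintheorem}

Graph manifold groups are virtually block groups, so they are also covered.

In Section~\ref{sec:blocks} we show that quasi-isometries preserve blocks and flats. This is due to Kapovich and Leeb \cite{KL97} for graph manifolds, and to Margolis and Nguyen \cite{MN24} when each flat lies between just two blocks. We handle any number of blocks by a counting argument: an exponentially large family of parallel lines cannot pass through a flat quickly.

Section~\ref{sec:patterns} is about line patterns. Theorem~\ref{thm:slopes} decides whether there is a pattern preserving quasi-isometry that pairs up lines in an allowed way. When there is one, the theorem lets us choose its slope freely on every line that is not in a rigid piece. In particular it answers Question~\ref{q:patterns} for all patterns. The proof rests on the rigidity theorem of \cite{CM11} and on Cashen's JSJ decomposition \cite{Cas16}. It adapts constructions of Behrstock and Neumann \cite{BN08} for surfaces and of Papasoglu and Whyte \cite{PW02} for free products. The closest earlier result is that of Cashen and Martin \cite{CMar17}, who use stretch factors and orientations to reduce the classification of groups with two-ended splittings to their rigid vertices. Their maps preserve a coloring of the lines. For us the allowed pairs of lines form an arbitrary relation, which changes with the stretching accumulated so far.

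We prove the Main Theorem in Section~\ref{sec:classification}. The idea of controlling accumulated stretching by a finite set of strategies comes from Cashen's classification of tubular groups \cite{Cas10}. We use two strategies and switch between them, as is done for energy games \cite{JLR13}. Section~\ref{sec:examples} contains examples.

\section{Preliminaries}

\subsection{Coarse Geometry}
A \emph{$K$--quasi-isometry} has multiplicative and additive constants $K$ and $K$--dense image. Two maps are \emph{$K$--close} if they differ by at most $K$ at every point, and \emph{close} if they are $K$--close for some $K$. The word \emph{uniform} means that the constants do not depend on the block, flat, piece or line under consideration.

We will build maps between trees of spaces one vertex space at a time. Suppose we have an isomorphism of the underlying trees and uniform quasi-isometries between corresponding vertex spaces. Suppose that, up to uniformly bounded error, these take edge spaces onto the corresponding edge spaces and agree on them. Then their union is a quasi-isometry, because both it and the union of the coarse inverses are coarsely Lipschitz.

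\subsection{Line Patterns}\label{sec:prelimpatterns}
Let $B$ be a Cayley tree of $F$. Let $\{w_e\}$ be a finite nonempty family of elements that generate pairwise non-conjugate maximal cyclic subgroups. The associated \emph{line pattern} $\lines$ consists of the axes of the conjugates of the $w_e$. The axis of $gw_eg^{-1}$ has \emph{type} $e$, and we parameterize it so that $gw_eg^{-1}$ translates by $+1$. An affine map between lines then has a well defined \emph{slope}. There is a computable bound on the length of the overlap of two distinct lines.

An \emph{equivalence} $\lines\to\lines'$ is a quasi-isometry $B\to B'$ that, up to finite Hausdorff distance, induces a bijection from $\lines$ to $\lines'$. We may replace $B$ by any other geometric model of $F$, or of a finite index subgroup, keeping the types and parameters of the lines.

The \emph{decomposition space} of $\lines$ is the quotient of $\partial B$ in which the two ends of each line are identified. An equivalence induces a homeomorphism of decomposition spaces. A pattern in a non-abelian free group is \emph{rigid} if its decomposition space is connected and has no cut points or cut pairs. It is a \emph{surface pattern} if it consists of the boundary lines in the universal cover of a compact hyperbolic surface. In that case the decomposition space is a circle.

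We use three known results.

\begin{theorem}[Whitehead, Otal \cite{Ota92}; see {\cite[Sections 3 and 4]{CM11}}]\label{thm:grushko}
One can compute a free splitting $F=F_0*F_1*\dots*F_k$ such that each $w_e$ is conjugate into some $F_i$ with $i\geq1$, and the pattern induced on each of $F_1,\dots,F_k$ has connected decomposition space.
\end{theorem}

Choose a basis adapted to this splitting. The subtrees spanned by the cosets of $F_1,\dots,F_k$ are the \emph{factors}. If $F_i$ is cyclic then its factors are single lines. Two lines lie in the same factor if and only if their ends lie in the same component of the decomposition space. Hence an equivalence restricts to equivalences between factors.

\begin{theorem}[Cashen \cite{Cas16}]\label{thm:jsj}
Suppose $F$ is non-abelian and the decomposition space is connected. Its cut points and uncrossed cut pairs determine a bipartite tree on which $F$ acts cocompactly. The vertex groups of one kind are maximal cyclic, and stabilize the cut points and uncrossed cut pairs. In each vertex group of the other kind, the lines of $\lines$ and the axes of the incident edge groups form a rigid pattern or a surface pattern.
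\end{theorem}

This splitting is computable; see \cite{CMan15} or \cite[Theorem 13.3]{Kri18}. We call the minimal subtrees of the non-cyclic vertex groups \emph{pieces}. Enlarge $\lines$ by the axes of the cyclic vertex groups, and call the lines that were not already present \emph{added}. Then $B$ is equivariantly quasi-isometric to a tree of spaces whose vertex spaces are the pieces and the lines, with each line adjacent to a finite, positive number of pieces. This structure is determined by the topology of the decomposition space, so equivalences preserve it.

\begin{theorem}[Cashen--Macura \cite{CM11}]\label{thm:rigid}
Let $\lines$ and $\lines'$ be rigid.
\begin{enumerate}
\item $F$ and $F'$ act geometrically on cube complexes between which every equivalence $\lines\to\lines'$ is close to an isometry.
\item One can compute a $K$ such that every equivalence $\lines\to\lines'$ is close to a $K$--quasi-isometry $B\to B'$.
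\end{enumerate}
\end{theorem}

Part (1) is the Rigidity Theorem of \cite{CM11}. Part (2) is not stated there, but is read off from its proof as follows. Choose bases that minimize the two Whitehead graphs, and let $b$ bound the valences in both. Take two triples in $\partial B$ that avoid the ends of the lines. Let $d$ be the distance between their centers, and let $N$ be the number of indecomposable cut sets of size at most $b$ that separate them. Each edge gives such a cut set, so $d\leq N$. By \cite[Section 5.2]{CM11} we have $N\leq c(1+d)$, where $c$ bounds the number of these cut sets whose pruned core contains a given vertex. The diameters of the pruned cores have an explicit bound \cite[Section 4.6]{CM11}, so we can compute a $c$ that works for both patterns. Since $N$ is a topological invariant, the map that an equivalence induces on centers of triples is a $c$--quasi-isometry.

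The cube complexes in (1) are hyperbolic. It follows that an equivalence of rigid patterns is uniformly close to an affine map on each line. The absolute value of the slope is a ratio of translation lengths in the cube complexes, so it depends only on the types of the two lines.

\begin{definition}
A line is \emph{stiff} if it is adjacent to a rigid piece of its factor, and \emph{flexible} otherwise.
\end{definition}

Thus an equivalence of arbitrary patterns preserves stiffness, and is close to an affine map on each stiff line.

\subsection{Block Groups}

\begin{definition}\label{def:block}
A \emph{block group} is a group $G$ with a \emph{block decomposition}. This is a splitting over a finite connected bipartite graph with at least one edge, in which each edge $e$ joins a \emph{block vertex} $v(e)$ to a \emph{flat vertex} $c(e)$, such that:
\begin{enumerate}
\item Each block vertex group is $F_v\times\langle t_v\rangle$, with $F_v$ free of finite rank at least two.
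\item Each flat vertex $c$ has valence at least two, and its group $G_c$ is $\Z^2$.
\item The edge $e$ identifies $G_{c(e)}$ with $\langle w_e\rangle\times\langle t_{v(e)}\rangle$. The elements $w_e$ with $v(e)=v$ generate pairwise non-conjugate maximal cyclic subgroups of $F_v$.
\item Write $t_e$ for the element of $G_{c(e)}$ identified with $t_{v(e)}$. The elements $t_e$ with $c(e)=c$ are pairwise linearly independent.
\item Each $G_c$ is undistorted in $G$.
\end{enumerate}
\end{definition}

The $w_e$ with $v(e)=v$ define a line pattern $\lines_v$ in a Cayley tree $B_v$ of $F_v$. We call $e$ stiff or flexible according to its lines. For each edge $e$ at $c$, the pair $(w_e,t_e)$ is a basis of $V_c=G_c\otimes\R$. Let $\beta_e\colon V_c\to\R$ be the first coordinate in this basis.

The group $G$ acts geometrically on the following geodesic space $X$. Over each block vertex of the Bass--Serre tree put a \emph{block} $B_v\times\R$. Its lines $\{x\}\times\R$ are \emph{fibers}. Over each flat vertex put a \emph{flat}, an affine plane modeled on $V_c$. The edges at a block vertex correspond to the lines $\ell\in\lines_v$. For each of them, join $\ell\times\R$ to the adjacent flat by a \emph{collar} $\R^2\times[0,1]$. The collar realizes an affine identification that takes the two coordinate vectors to $w_e$ and $t_e$.

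The components of the complement of a flat are its \emph{sides}. A flat over $c$ has one side for each edge at $c$.

\begin{lemma}\label{lem:beta}
Let $E$ be a flat and let $Y$ be the closure of its side corresponding to $e$. Let $B\times\R\subset Y$ be the block adjacent to $E$, attached along $\ell\times\R$. There is a map $\beta\colon Y\to\ell$, uniformly Lipschitz for the path metric on $Y$, whose restriction to $E$ is affine with linear part $\beta_e$. The preimage of the midpoint of an edge of $\ell$ lies in a uniformly bounded number of collars.
\end{lemma}

\begin{proof}
On $B\times\R$, project to $B$ and then to the nearest point of $\ell$. Extend this across the collar of $\ell$ to $E$. For each other line $\ell_1$ of $B$, the projection of $\ell_1$ to $\ell$ is uniformly bounded. Choose a vertex in it, send everything beyond the collar of $\ell_1$ to that vertex, and interpolate linearly across the collar. The preimage of a midpoint lies in the collars of the lines through that midpoint.
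\end{proof}

This proof does not use condition (5). The following splitting is well known \cite{AM22,DT23}.

\begin{proposition}\label{prop:tori}
Given a linearly growing $\phi$, one can compute an $n\geq1$ and a block decomposition of $G_{\phi^n}$.
\end{proposition}

\begin{proof}
Some power $\phi^n$ is an efficient Dehn twist; see \cite{CL99} and \cite[Section 2.4]{AM22}. Put $G=G_{\phi^n}$, and let $\chi\colon G\to\Z$ be the quotient by $F$. Efficiency gives the following. The group $F$ acts cocompactly on a nontrivial tree, with maximal cyclic edge stabilizers and finitely generated non-abelian vertex stabilizers $F_v$. The action extends to $G$, with vertex stabilizers $F_v\times\langle t_v\rangle$. Here $\chi(t_v)=1$, and $F_v$ is the centralizer of $t_v$ in $F$.

The edges with a given $F$--stabilizer $\langle u\rangle$ form a subtree. It is finite, because $\langle u\rangle$ is its own normalizer in $F$. Its stabilizer in $G$ is $\langle u,t_v\rangle\cong\Z^2$, for any of its vertices $v$. Replace each such subtree by the cone on its vertices. The resulting splitting satisfies (1)--(3). It satisfies (4) because the $t_v$ are distinct and $\chi(t_v)=1$.

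Condition (5) holds for every splitting of $G$ that satisfies (1)--(4). Indeed, a nontrivial element of $F$ has metabelian centralizer in $G$, so $\chi(t_e)\neq0$ for all $e$. Extend $\chi$ to an equivariant Lipschitz function on $X$ that is affine on each flat. Given a flat $E$, send each point of a side to the unique point of $E$ with the same values of $\beta$ and $\chi$. This is a Lipschitz retraction of $X$ onto $E$.

To find a decomposition, enumerate powers of $\phi$, graphs of groups satisfying (1)--(4), and Tietze transformations between the corresponding presentations.
\end{proof}

\section{Quasi-isometries Preserve Blocks}\label{sec:blocks}

Let $X$ be the model space of a block group. Flats are undistorted in $X$. So are blocks, since a path that leaves a block through a flat must return through the same flat.

\begin{lemma}\label{lem:bundle}
Let $B$ be a regular tree of valence $d\geq3$, and let $\psi\colon B\times\R\to X$ be a quasi-isometric embedding. The image of $\psi$ lies in the $R$--neighborhood of a block, where $R$ depends only on $X$, $d$ and the constants of $\psi$.
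\end{lemma}

\begin{proof}
For a vertex $y$ of $B$, call $\psi(y,\cdot)$ a \emph{strand}. We may assume that the strands are continuous. Let $N$ be large. For a vertex $x$ and a time $s$, the \emph{bundle} at $(x,s)$ is the family of points $\psi(y,s)$ with $d(x,y)\leq N$. It has diameter $O(N)$ and $V\geq2^N$ members.

For $T\geq0$ and any flat $E$, at most $O((N+T)^2)$ of these $V$ strands meet $E$ or an adjacent collar during $[s,s+T]$. Indeed, during that time they stay in a ball of radius $O(N+T)$. As $E$ is undistorted, the part of this ball in $E$ and its collars is covered by $O((N+T)^2)$ unit balls. Each unit ball meets boundedly many strands.

Let $m$ bound the number of sides of a flat, and put $\delta=1/(10md)$. We claim that, if $N$ is large, no flat has two sides that each contain $\delta V$ members of a bundle.

Suppose that $E$ does, for the bundle at $(x,s)$, and put $T=N^2$. In each of the two sides, at least $\delta V-O(N^4)$ strands stay there throughout $[s,s+T]$. So there are points $z_0,z_1\in E$ within $O(N)$ of the bundles at $(x,s)$ and $(x,s+T)$. Their distance is at least a constant times $N^2$. By condition (4), the functions $\beta$ of the two sides are affine coordinates on $E$. Hence, for one of the two sides, $|\beta(z_1)-\beta(z_0)|$ is at least a constant times $N^2$.

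Consider a strand that stays in this side. At time $s$ it is joined to $E$ by a path of length $O(N)$ in the closure of the side. This path ends within $O(N)$ of $z_0$ in $E$, so $\beta$ has the value $\beta(z_0)+O(N)$ on the strand. Likewise it has the value $\beta(z_1)+O(N)$ at time $s+T$. Thus all these strands meet the preimage of one edge midpoint, about halfway between $\beta(z_0)$ and $\beta(z_1)$. By Lemma~\ref{lem:beta}, only $O(N^4)$ strands can do so. This contradicts $V\geq2^N$ and proves the claim.

It follows that for each flat $E$ and each bundle, one side of $E$ contains all but $V/(10d)+O(N^2)$ members of the bundle. This side does not change when $s$ changes by at most $1$, since only $O(N^2)$ strands cross $E$. It does not change when $x$ moves to an adjacent vertex, since the two bundles share at least $V/(d+1)$ members. So each flat has a \emph{preferred side}, the same for all bundles.

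Start at any block. If it is not on the preferred side of some adjacent flat, cross that flat to the block on its preferred side, and repeat. The sides that we enter are nested, they recede from the starting block, and each contains a member of a fixed bundle. So the process stops, at a block that is on the preferred side of every adjacent flat. If $\psi(x,s)$ lies beyond one of these flats, then the bundle at $(x,s)$ has members on two sides of that flat, so $\psi(x,s)$ is within $O(N)$ of it. Hence the whole image is within $O(N)$ of the block.
\end{proof}

\begin{theorem}[Blocks are preserved]\label{thm:blocks}
A quasi-isometry $\Phi\colon X\to X'$ between the model spaces of block groups induces an isomorphism of Bass--Serre trees. It takes each block and each flat to within uniformly bounded Hausdorff distance of the corresponding one. On each block it is uniformly close to a map
\[(x,s)\mapsto(f(x),h(x,s)),\]
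where $f$ is an equivalence of line patterns and the maps $h(x,\cdot)$ are uniform quasi-isometries of $\R$.
\end{theorem}

\begin{proof}
No block lies in a neighborhood of another. So Lemma~\ref{lem:bundle}, applied to $\Phi$ and to a coarse inverse, gives a bijection of blocks with uniformly bounded Hausdorff distances.

If two blocks are adjacent to a common flat, then large neighborhoods of them intersect in a set at bounded Hausdorff distance from that flat. Otherwise they are separated by two flats adjacent to a common block. The intersection then lies near a fiber, because distinct lines have bounded overlap. A plane does not quasi-isometrically embed in a line, so $\Phi$ preserves flats and adjacency.

Each fiber is uniformly near two distinct flats adjacent to its block. Its image therefore lies uniformly near a fiber. The same holds for the coarse inverse, which gives the last statement.
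\end{proof}

\section{Line Patterns with Prescribed Slopes}\label{sec:patterns}

\subsection{Matches and Profiles}
Consider an affine map of slope $\mu$ from a line of type $e$ to a line of type $e'$. Its \emph{match} is $(e,e',\mu)$ if both lines are stiff, and $(e,e',\sign\mu)$ if both are flexible. An equivalence $f$ has a slope on each stiff line, and preserves or reverses the direction of each flexible line. So it too has a match $m(f,\ell)$ on every line $\ell$.

\begin{definition}
The \emph{profile} of $f$ is the set $\{m(f,\ell)\mid\ell\in\lines\}$. For a set $S$ of matches and $m\in S$, the pair $(S,m)$ is \emph{realizable} if some profile contains $m$ and is contained in $S$. The set $S$ is \emph{admissible} if $(S,m)$ is realizable for all $m\in S$.
\end{definition}

In other words, the admissible sets are the unions of profiles, including the empty union.

\begin{theorem}[Prescribing slopes]\label{thm:slopes}
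Let $\lines$ and $\lines'$ be line patterns in non-abelian free groups.
\begin{enumerate}
\item One can compute a finite set of matches, with rational last entries, that contains every profile. For a subset $S$ of it and $m\in S$, one can decide whether $(S,m)$ is realizable.
\item For every $L$ there is a $K$ with the following property. Let $\psi\colon\ell_0\to\ell_0'$ be an affine map with match $m_0$, and let $(S,m_0)$ be realizable. For each $m\in S$, let $\rho(m)$ be the slope of some affine map with match $m$. Suppose that these slopes, and that of $\psi$, have absolute values in $[1/L,L]$. Then there is an equivalence $f$, with profile contained in $S$, such that:
\begin{itemize}
\item $f$ is a $K$--quasi-isometry, and is $K$--close to $\psi$ on $\ell_0$;
\item on every other line $\ell$, it is $K$--close to an affine map of slope $\rho(m(f,\ell))$.
\end{itemize}
\end{enumerate}
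\end{theorem}

The rest of this section is the proof.

\subsection{Rigid Patterns}

\begin{lemma}\label{lem:rigid}
Part (1) of Theorem~\ref{thm:slopes} holds for rigid patterns.
\end{lemma}

\begin{proof}
The absolute value of a slope depends only on the two types. So we may work with signs in place of slopes, provided we then compute the slopes that occur.

Let $K$ be as in Theorem~\ref{thm:rigid}, and regard equivalences as maps $F\to F'$. Compute an $M$ such that a $K$--quasi-isometry takes each geodesic to within Hausdorff distance $M$ of a geodesic. Call a map $f$ from the $r$--ball $U$ about $x\in F$ to $F'$ \emph{legal} if the following hold.
\begin{enumerate}
\item[(a)] It is a $K$--quasi-isometric embedding, and every vertex within $K+1$ of $f(x)$ is within $K$ of $f(U)$.
\item[(b)] For each line $\ell$ through $x$, the set $f(\ell\cap U)$ lies within $M$ of a line $\ell'$. The types of $\ell$ and $\ell'$ and the direction of $f$ are allowed by $S$.
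\item[(c)] For each line $\ell'$ passing within $K$ of $f(x)$, there is a line $\ell$ passing within $K(2K+M)$ of $x$ such that $f(\ell\cap U)$ lies within $M$ of $\ell'$.
\end{enumerate}

Take $r$ computably large. An equivalence that is a $K$--quasi-isometry with profile in $S$ is then legal on every $r$--ball. Conversely, suppose $f\colon F\to F'$ is legal on every $r$--ball. It is a quasi-isometric embedding, since local quasi-geodesics in a tree are quasi-geodesics. Its image is $K$--dense by (a) and connectedness of $B'$. Distinct lines have bounded overlap, so the line $\ell'$ in (b) is the same at adjacent vertices of $\ell$. Thus lines go to lines, and by (c) every line of $\lines'$ is an image. So $f$ is an equivalence with profile in $S$.

Call a legal map on the $r$--ball about $1$ a \emph{tile} if it sends $1$ to $1$. There are finitely many tiles. An everywhere legal $f$ assigns to $x$ the tile $y\mapsto f(x)^{-1}f(xy)$. Since $B$ is a tree, an assignment of tiles arises in this way exactly when tiles at adjacent vertices agree on their overlap, up to translation. Repeatedly discard any tile that, across some edge at $1$, agrees with no remaining tile. The survivors are precisely the tiles that occur in everywhere legal maps. This decides realizability.

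To compute a slope, take a surviving tile that sends $\ell$ to $\ell'$. Extend it outward by a fixed rule, in which each new tile depends only on the previous tile and the label of the edge. The tiles along a ray of $\ell$ are eventually periodic. Let $w$ and $w'$ be the generators that translate $\ell$ and $\ell'$ by $+1$. We then find $k>0$ and $u\in F'$ such that $f(w^ky)=uf(y)$ on a subray. The element $u$ fixes an end of $\ell'$, so $u=(w')^j$ for some $j$. The slope is $j/k$.
\end{proof}

\subsection{Surface Patterns}
The next lemma refines the theorem on fattened trees in \cite{BN08}. In it, boundary lines carry the boundary orientation.

\begin{lemma}\label{lem:surface}
Let $\Sigma$ and $\Sigma'$ be oriented universal covers of compact hyperbolic surfaces with nonempty geodesic boundary. Color their boundary lines by finite sets $C$ and $C'$, so that the lines of each color are coarsely dense. Let $R\subset C\times C'$ project onto both factors.

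For every $L$ there is a $K$ with the following property. Let $\rho\colon R\to[1/L,L]$, and let $\psi\colon a_0\to a_0'$ be an affine map between boundary lines with slope in $[1/L,L]$. Then there is a $K$--biLipschitz homeomorphism $\Sigma\to\Sigma'$ that is $K$--close to $\psi$ on $a_0$. It takes every other boundary line to a line such that the pair of colors $r$ lies in $R$, and is $K$--close there to an affine map of slope $\rho(r)$.
\end{lemma}

\begin{proof}
An \emph{arc} is the common perpendicular of two boundary lines, and its endpoints are its \emph{feet}. Fix invariant decompositions of $\Sigma$ and $\Sigma'$ into right-angled hexagons, and call their arcs \emph{standard}.

Let $\alpha$ be an arc from $a$ to $b$, with a chosen side. A \emph{chain across $\alpha$} is a sequence of lines $u_1,\dots,u_k$ on that side, with $k\geq1$, such that $a,u_1,\dots,u_k,b$ are distinct and in order. The arcs of the chain are those that join consecutive terms of this list. Together with $\alpha$ they cut out a right-angled polygon.

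There is a $D$, larger than the lengths of the standard arcs, with the following property.
\begin{itemize}
\item[$(*)$] Across any standard arc $\sigma$ there is a chain with any prescribed sequence of colors. Its arcs have length at most $D$, consecutive arcs are within $D$ of each other, and the first and last are within $D$ of $\sigma$.
\end{itemize}
To see this for $k$ colors, attach to $\sigma$ a strip of $k-1$ hexagons that turns alternately left and right. Let $\sigma_1,\dots,\sigma_k$ be its other frontier arcs, in order; if $k=1$ take $\sigma_1=\sigma$. Consecutive terms of $\sigma,\sigma_1,\dots,\sigma_k,\sigma$ are a bounded distance apart. By coarse density we can choose $u_i$ of the required color, strictly beyond $\sigma_i$ and a bounded distance from it.

We now cut $\Sigma$ and $\Sigma'$ into corresponding polygons. Each time we pair a line $a$ with a line $a'$, we choose an affine map $\psi_a\colon a\to a'$ of the required slope. Let $D_1$ be a constant that is large compared with $D$ and the sizes of the hexagons, and put $D_2=(L+1)D_1$. We maintain the following condition: paired arcs have length at most $D$, and their feet correspond under the maps $\psi_a$ up to an error of $D_2$.

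To begin, put $\psi_{a_0}=\psi$ and take a standard arc from $a_0$ to a line $b$. By $(*)$ there is an arc of length at most $D$ from $a_0'$ to a line $b'$ of related color, whose foot is near the required point. Choose $\psi_b$ to match the other two feet. Apply the following step on both sides of these arcs, and then beyond each new pair of arcs.

Let $\alpha$ from $a$ to $b$ be paired with $\alpha'$ from $a'$ to $b'$. Fix $T$ large compared with $L$ and $D_2$. Let $p\in a$ and $q\in b$ lie at distance $T$ beyond the feet of $\alpha$. Then $\psi_a(p)$ and $\psi_b(q)$ lie far beyond the feet of $\alpha'$. Take the union of the hexagons that meet $\alpha$ or the segments from its feet to $p$ and $q$. Its frontier gives a chain $u_1,\dots,u_k$ across $\alpha$ whose arcs are standard. The first and last arcs have feet within one hexagon side of $p$ and $q$. Two distinct lines meet at most two common hexagons, so each $u_i$ meets the union in a segment whose length is bounded independently of $T$. In the same way, $\psi_a(p)$ and $\psi_b(q)$ give a chain $u'_1,\dots,u'_l$ across $\alpha'$.

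Use $(*)$ to insert, across the arc from $u_k$ to $b$, a chain of $l$ lines whose colors are related to those of $u'_1,\dots,u'_l$. Likewise insert, across the arc from $a'$ to $u'_1$, a chain of $k$ lines whose colors are related to those of $u_1,\dots,u_k$. Both chains now have $k+l$ lines. Pair them in order; paired lines have related colors.

The new feet on $a$, $b$, $a'$ and $b'$ are within $D_1$ of $p$, $q$, $\psi_a(p)$ and $\psi_b(q)$. The two feet on each new line $u$ are within $D_1$ of each other, and the same holds for its partner. Choose $\psi_u$ to match one of these feet exactly. All errors are then at most $D_2$, which completes the step.

Arcs of length at most $D$ form a locally finite family, so the polygons exhaust $\Sigma$ and $\Sigma'$. Their diameters are bounded in terms of $T$, so they have finitely many isometry types. Map each polygon to its partner by a uniformly biLipschitz homeomorphism that is affine on the sides. On each line $a$ the feet are boundedly spaced, so the resulting map is uniformly close to $\psi_a$.
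\end{proof}

\subsection{Connected Decomposition Spaces}
Suppose both decomposition spaces are connected, and enlarge the patterns as in Section~\ref{sec:prelimpatterns}. A \emph{flag} is a pair consisting of a piece and an adjacent line. Its \emph{type} is its orbit, and there are finitely many types.

A \emph{flag match} is a triple $(a,a',\mu)$, in which $a$ and $a'$ are types of flags for $\lines$ and $\lines'$. We require that their pieces be both rigid or both surfaces, that their lines be both added or both original, and that their lines be both stiff or both flexible. In the flexible case $\mu=\pm1$. In the stiff case $\mu$ is one of the slopes that occur in equivalences between rigid pieces, measured in the parameters given by $F$ and $F'$. By Lemma~\ref{lem:rigid} the flag matches form a computable finite set. A flag match on original lines has an underlying match.

An equivalence between pieces \emph{fits} $(a,a',\mu)$ at a flag of type $a$ if it takes that flag to one of type $a'$, with slope $\mu$ when the pieces are rigid, and with direction $\sign\mu$ when they are surfaces. Given $S$, call a set $\flags$ of flag matches \emph{consistent} if each $(a,a',\mu)\in\flags$ satisfies the following.
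\begin{enumerate}
\item[(i)] If its lines are original, then its underlying match lies in $S$.
\item[(ii)] Given flags of types $a$ and $a'$, there is a bijection between the sets of flags at their two lines that pairs the given flags. The types $b,b'$ of every pair in this bijection satisfy $(b,b',\mu)\in\flags$.
\item[(iii)] There is an equivalence between the two pieces that fits $(a,a',\mu)$ at some flag, and fits some member of $\flags$ at every flag.
\end{enumerate}

Consistency is decidable. This is clear for (i) and (ii), and Lemma~\ref{lem:rigid} handles (iii) for rigid pieces. For surface pieces, orient the two universal covers. Color each boundary line by its flag type and by whether its parameter agrees with the boundary orientation. Each color that occurs is invariant under a subgroup of index at most two, so it is coarsely dense. An equivalence induces a homeomorphism of circles. So, after possibly reversing the orientation of $\Sigma'$, it preserves the boundary orientation of every line, and the pairs of colors that it uses form a relation that projects onto both color sets. Conversely, given such a relation $R$ and $r\in R$, Lemma~\ref{lem:surface} provides an equivalence that uses $r$ and uses only pairs from $R$. Thus (iii) is a finite check.

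An equivalence preserves the tree of pieces and lines. If its profile lies in $S$, then the flag matches that it induces form a consistent set. So if $(S,m_0)$ is realizable, then some consistent $\flags$ has a member over $m_0$. We now show that such an $\flags$ yields the map required in part (2) of Theorem~\ref{thm:slopes}. This also proves the converse implication, and so part (1).

Assign a slope to each $(a,a',\mu)\in\flags$. If its lines are flexible and original, take $\rho$ of the underlying match. Otherwise take $\mu$. Fix an equivalence as in (iii) for each member of $\flags$. Start with $\psi$ on $\ell_0$, and pair the flags at $\ell_0$ with those at $\ell_0'$ using (ii).

Suppose we have an affine map $\ell\to\ell'$, and paired flags $(P,\ell)$ and $(P',\ell')$ with a flag match in $\flags$. Translate the fixed equivalence for this flag match so that it takes $(P,\ell)$ to $(P',\ell')$.

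If $P$ is rigid, this equivalence has the correct slope on $\ell$. The stabilizer of the flag acts cocompactly on $\ell$, so a further translation makes it uniformly close to the given affine map. Use it on $P$.

If $P$ is a surface, let $R$ be the relation on colors used by this equivalence, with orientations chosen as above. For each pair in $R$ choose a member of $\flags$ that it fits. Apply Lemma~\ref{lem:surface} to the given affine map, with the slopes assigned to these members, and use the resulting map on $P$.

In both cases, each other flag $(P,\ell_1)$ now has a flag match in $\flags$, and the map on $P$ is uniformly close on $\ell_1$ to an affine map of the assigned slope. Use that affine map on $\ell_1$, pair the remaining flags at $\ell_1$ by (ii), and continue outward. The constants depend only on $L$ and the two patterns, so the union of these maps is the required equivalence.

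\subsection{Free Products}
If just one of the decomposition spaces is connected then there are no equivalences. Suppose both are disconnected. The theorem holds for a pair of factors. For non-cyclic factors we have just proved it, for two cyclic factors it is trivial, and a cyclic factor is not equivalent to a non-cyclic one.

Let $J$ be the set of pairs of orbits of factors that admit an equivalence with profile in $S$. If $(S,m_0)$ is realizable, then $J$ projects onto the orbits of factors on both sides, and $(S,m_0)$ is realizable for the factors containing $\ell_0$ and $\ell_0'$. These conditions are decidable. It remains to construct the map in part (2) from them. We follow the method of \cite{PW02}.

Pass to finite index subgroups in which the free factors $F_0$ and $F_0'$ of Theorem~\ref{thm:grushko} have rank at least two. Replace $J$ by the set of all pairs of orbits lying over it. As a model for $F$, take the universal cover of a rose for $F_0$ joined by $k$ edges to roses for $F_1,\dots,F_k$. Call the lifts of the first rose \emph{hubs}. Each vertex of a factor is joined to one hub. Each vertex of a hub is joined to one factor from each orbit. Do the same for $F'$.

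Start with the map between the factors of $\ell_0$ and $\ell_0'$ given by the theorem. Every other factor has an \emph{entry vertex}, the one nearest to the starting factor.

Suppose we have a uniform equivalence $g\colon P\to P'$ between factors, which takes entry vertex to entry vertex unless $P$ is the starting factor. Choose a sufficiently sparse net in $P$. The Voronoi cells of this net and of its image partition the vertices of $P$ and $P'$ into corresponding, uniformly bounded sets, each with at least two elements. Discard the entry vertices.

Take a pair of corresponding cells. Collapse each to a point, and let $H$ and $H'$ be the trees formed by these points and the hubs joined to them. These trees have bounded valence and are bushy, so we can choose a quasi-isometry $H\to H'$ that matches the two points.

For each orbit, the new factors from that orbit are attached along a coarsely dense subset of $H$. Divide them into coarsely dense subfamilies, one for each pair in $J$ that contains this orbit. Do the same in $H'$. Whyte \cite{Why99} showed that a quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry is close to a bijection. So, for each pair in $J$, the two subfamilies admit a bijection close to our map $H\to H'$. There are only finitely many possible configurations $(H,H')$, so all of these choices can be made uniformly.

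On each new pair of factors choose a uniform equivalence with profile in $S$ and slopes $\rho$. Translate it so that it takes entry vertex to entry vertex, and continue outward. The union of the maps on factors and hubs is coarsely Lipschitz, and so is the union of their coarse inverses. This completes the proof of Theorem~\ref{thm:slopes}.\qed

\section{Classification}\label{sec:classification}

\subsection{Matchings}\label{sec:matchings}
Let $G$ and $G'$ be block groups.

\begin{definition}
Let $c$ and $c'$ be flat vertices of the two decompositions. A \emph{flat map} is a linear isomorphism $A\colon V_c\to V_{c'}$ that takes the lines $\R t_e$ bijectively to the lines $\R t_{e'}$. We write $e\mapsto Ae$ for the resulting bijection of edges, and require that $Ae$ be stiff exactly when $e$ is. Define numbers $\lambda$, $\mu$ and $\nu$ by
\[At_e=\lambda(A,e)\,t_{Ae},\qquad Aw_e=\mu(A,e)\,w_{Ae}+\nu(A,e)\,t_{Ae}.\]
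Let $m(A,e)$ be the match of an affine map of slope $\mu(A,e)$ from a line of type $e$ to a line of type $Ae$.
\end{definition}

\begin{definition}
A nonempty set $\M$ of flat maps is a \emph{matching} if, for all block vertices $v$ and $v'$ and all $\lambda\in\R$, the set
\[S(v,v',\lambda)=\{m(A,e)\mid A\in\M,\ v(e)=v,\ v(Ae)=v',\ \lambda(A,e)=\lambda\}\]
is admissible for $\lines_v$ and $\lines_{v'}$. It is \emph{bounded} if the numbers $|\lambda(A,e)|^{\pm1}$, for $A\in\M$, are bounded.
\end{definition}

If $d$ and $e$ are distinct edges at $c$, then computing $\beta_{Ae}(At_d)$ in two ways gives
\begin{equation}\label{eq:mu}
\mu(A,e)=\lambda(A,d)\,\frac{\beta_{Ae}(t_{Ad})}{\beta_e(t_d)}.
\end{equation}
The fraction is a nonzero rational number that depends only on the bijection of edges. If $c$ has valence two, then the two numbers $\lambda(A,e)$ can be chosen independently. If $c$ has valence at least three, then \eqref{eq:mu} shows that the bijection of edges determines their ratios.

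\subsection{From Quasi-isometries to Matchings}

\begin{proposition}\label{prop:necessary}
If $G$ and $G'$ are quasi-isometric then there is a bounded matching.
\end{proposition}

\begin{proof}
Let $\Phi\colon X\to X'$ be a quasi-isometry, and apply Theorem~\ref{thm:blocks}. To each block assign the number
\[\lambda=\limsup_{s\to+\infty}h(x,s)/s.\]
It is independent of $x$, and $|\lambda|^{\pm1}$ is uniformly bounded. For each flat $E$ we will find a flat map $A_E$ that induces the same bijection of edges as $\Phi$ and has the following property. If a block is adjacent to $E$ along a line $\ell$ of type $e$, and has number $\lambda$ and base map $f$, then
\[\lambda(A_E,e)=\lambda\quad\text{and}\quad m(A_E,e)=m(f,\ell).\]

Choose origins in $E$ and in its image. For each edge $e$ at $E$ write $e'$ for its image, and $f_e\colon\R\to\R$ for the restriction of the base map to the corresponding line. On $E$ we have $\beta_{e'}\circ\Phi=f_e\circ\beta_e+O(1)$.

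Suppose $E$ has at least three sides. Rescale three of the $\beta_e$ so that the third is the sum of the other two, and do the same in the image. The rescaled maps satisfy $f_3(x+y)=f_1(x)+f_2(y)+O(1)$. Thus $f_3$ is additive up to bounded error. It is locally bounded, so it is close to a linear map, and then so are $f_1$ and $f_2$. Hence $\Phi|_E$ is close to a linear map; this observation is from \cite{MSW11}. That linear map has the required property.

Suppose $E$ has two sides, corresponding to $d$ and $e$. Define $A_E$ by the two required values of $\lambda$. Restricting $\Phi$ to the line $\R t_d$ gives
\[f_e(s\,\beta_e(t_d))=h(x,s)\,\beta_{e'}(t_{d'})+O(1),\]
where $h$ belongs to the block on the side of $d$. Comparing with \eqref{eq:mu}, we see that the direction of $f_e$ is the sign of $\mu(A_E,e)$. If $f_e$ is close to an affine map, as it is when $e$ is stiff, then its slope is $\mu(A_E,e)$. So the matches agree.

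Let $\M$ be the set of all $A_E$. Then $S(v,v',\lambda)$ is the union of the profiles of the base maps of those blocks over $v$ that go to blocks over $v'$ and have number $\lambda$. So it is admissible.
\end{proof}

\subsection{From Matchings to Quasi-isometries}
The numbers $\nu$ play no part in the definition of a matching. The next lemma explains why. Shears of this kind go back to Kapovich and Leeb \cite{KL98}.

\begin{lemma}\label{lem:shear}
Let $\lines$ be a line pattern in $B$, and let $(\nu_\ell)_{\ell\in\lines}$ be real numbers with $|\nu_\ell|\leq L$. There is a Lipschitz function $h\colon B\to\R$ that is close, on each $\ell$, to an affine function of slope $\nu_\ell$. The constants depend only on $\lines$ and $L$.
\end{lemma}

\begin{proof}
Choose a root in $B$, and call the point of a line nearest to the root its \emph{apex}. On an edge that lies in no line, let $h$ be constant. For any other edge, choose a line through it whose apex is as near to the root as possible, and let $h$ have the slope prescribed for that line.

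Suppose an edge of $\ell$ is assigned to a different line $\ell_1$. Then $\ell_1$ contains the whole segment from the apex of $\ell$ to that edge. Overlaps are bounded, so $h$ has the wrong slope on only boundedly many edges of $\ell$.
\end{proof}

\begin{proposition}\label{prop:sufficient}
If there is a bounded matching then $G$ and $G'$ are quasi-isometric.
\end{proposition}

\begin{proof}
A flat map is determined by its bijection of edges and two of its numbers $\lambda$. So the maps in a bounded matching $\M$ are uniformly biLipschitz, and the numbers $|\mu|^{\pm1}$ and $|\nu|$ are bounded.

We define the quasi-isometry outward from one flat. On that flat take an affine map whose linear part lies in $\M$.

Suppose we have an affine map on a flat $E$, with linear part $A\in\M$. Let $B_v\times\R$ be a new block adjacent to $E$, along a line $\ell_0$ of type $e$. Pair it with the block $B_{v'}\times\R$ on the side $Ae$ of the image flat. Put $\lambda=\lambda(A,e)$. Transported across the collars, the map on $E$ becomes a map
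\[\ell_0\times\R\to\ell_0'\times\R,\qquad(r,s)\mapsto(\psi(r),\ \lambda s+\nu(A,e)r+\mathrm{const}),\]
where $\psi$ is affine with match $m(A,e)$.

This match lies in the admissible set $S=S(v,v',\lambda)$. For each $m\in S$ choose $A_m\in\M$ and $e_m$ with $m(A_m,e_m)=m$ and $\lambda(A_m,e_m)=\lambda$. Apply Theorem~\ref{thm:slopes} to $\psi$, with $\rho(m)=\mu(A_m,e_m)$, to get an equivalence $f\colon B_v\to B_{v'}$. Apply Lemma~\ref{lem:shear} to get a function $h$ with slope $\nu(A,e)$ on $\ell_0$, and slope $\nu(A_m,e_m)$ on each other line on which $f$ has match $m$. On the block use the map
\[(x,s)\mapsto(f(x),\ \lambda s+h(x)).\]
This is a uniform quasi-isometry. After adding a constant to $h$, it is uniformly close to the given map on $\ell_0\times\R$.

On any other plane $\ell\times\R$ it is uniformly close to an affine map with linear part $A_m$, where $m=m(f,\ell)$. Use that affine map on the adjacent flat, and continue. Each $f$ is a bijection on lines and each flat map is a bijection on edges, so we obtain an isomorphism of Bass--Serre trees. All constants are uniform, so the union of the maps is a quasi-isometry.
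\end{proof}

\subsection{Detecting Bounded Matchings}
A bounded matching can be an infinite set. We show that its existence is equivalent to a finite condition.

The \emph{pinned} block vertices of $G$ form the smallest set with the following two properties.
\begin{enumerate}
\item[(P1)] If $d$ and $e$ are distinct edges at a flat vertex and $e$ is stiff, then $v(d)$ is pinned.
\item[(P2)] If a flat vertex of valence at least three has a pinned neighbor, then all its neighbors are pinned.
\end{enumerate}

\begin{lemma}
One can compute a finite set $\Lambda\subset\mathbb{Q}$ such that, in every matching, $\lambda(A,e)\in\Lambda$ whenever $v(e)$ is pinned.
\end{lemma}

\begin{proof}
A profile contains a match for each type of line. So a value of $\lambda$ that occurs in a matching at one edge at $v$ occurs at every edge at $v$, and it suffices to control one edge. In case (P1), Theorem~\ref{thm:slopes} leaves finitely many possibilities for $\mu(A,e)$, and hence for $\lambda(A,d)$ by \eqref{eq:mu}. In case (P2) there are finitely many possibilities for the ratios of the numbers $\lambda$ at the flat vertex. The lemma follows by induction.
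\end{proof}

The \emph{class} of a flat map $A$ consists of its bijection of edges, the signs of all the $\lambda(A,e)$, and the values of those for which $v(e)$ is pinned. We consider only classes in which these values lie in $\Lambda$. They form a computable finite list. By \eqref{eq:mu} and (P1), the class of $A$ determines every $m(A,e)$.

Within a class, the freedom is as follows. At a flat vertex of valence two, each unpinned $|\lambda(A,e)|$ is arbitrary. At a flat vertex of larger valence, either all neighbors are pinned and $A$ is determined, or none is and $A$ is determined up to a positive scalar.

Let $W$ be a set of classes. A \emph{state} is a pair $(\alpha,e)$, where $\alpha\in W$ and $e$ is an edge at the source of $\alpha$. A \emph{star} is a set of states such that:
\begin{itemize}
\item they have the same $v(e)$, the same $v(\alpha e)$ and the same sign of $\lambda$;
\item they have the same value of $\lambda$ if $v(e)$ is pinned;
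\item their matches form an admissible set.
\end{itemize}

\begin{theorem}[Finite criterion]\label{thm:finite}
There is a bounded matching if and only if one can choose
\begin{itemize}
\item a nonempty set $W$ of classes,
\item flat maps $A^+_\alpha$ and $A^-_\alpha$ in each class $\alpha\in W$, and
\item for each state $x$, stars $\Sigma^+(x)$ and $\Sigma^-(x)$ containing $x$,
\end{itemize}
such that the numbers $\lambda^\pm(\alpha,e)=|\lambda(A^\pm_\alpha,e)|$ satisfy
\[\lambda^+(y)\geq\lambda^+(x)\text{ for }y\in\Sigma^+(x),\qquad\lambda^-(y)\leq\lambda^-(x)\text{ for }y\in\Sigma^-(x).\]
\end{theorem}

\begin{proof}
Let $\M$ be a bounded matching, and let $W$ be the set of its classes. For $\alpha\in W$ there is an $A^+_\alpha$ in $\alpha$ such that, for every $e$, the number $\lambda^+(\alpha,e)$ is the supremum of $|\lambda(A,e)|$ over the $A\in\M$ in $\alpha$. This follows from the description of the freedom within a class.

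Given a state $x=(\alpha,e)$, choose $A_n\in\M$ in $\alpha$ with $|\lambda(A_n,e)|\to\lambda^+(x)$. The states of the pairs that contribute to $S(v(e),v(\alpha e),\lambda(A_n,e))$ form a star containing $x$. Along a subsequence this star is constant; call it $\Sigma^+(x)$. Each of its states $y$ has $\lambda^+(y)\geq|\lambda(A_n,e)|$ along the subsequence, so $\lambda^+(y)\geq\lambda^+(x)$. Taking infima gives $A^-_\alpha$ and $\Sigma^-(x)$ in the same way.

Conversely, suppose we have such data. We build a matching by processing pairs $(A,e)$. Start with one map $A^+_\alpha$, and process it at all its edges.

To process $(A,e)$, let $x$ be its state and put $\lambda=\lambda(A,e)$. Use the star $\Sigma^+(x)$ if $|\lambda|\geq1$, and $\Sigma^-(x)$ if $|\lambda|<1$. For each state $y=(\alpha_1,e_1)$ of this star, add a flat map $A_1$ in $\alpha_1$ with $\lambda(A_1,e_1)=\lambda$, chosen as follows.
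\begin{enumerate}
\item[(a)] If $v(e)$ is pinned, take $A^+_{\alpha_1}$.
\item[(b)] If it is not pinned and $c(e_1)$ has valence two, take $A^+_{\alpha_1}$ and change only its value of $\lambda$ at $e_1$.
\item[(c)] Otherwise take a positive multiple of $A^+_{\alpha_1}$.
\end{enumerate}
Then process $(A_1,e_2)$ for all $e_2\neq e_1$.

The matches of $(A,e)$ and of the pairs $(A_1,e_1)$ form an admissible subset of $S(v(e),v(Ae),\lambda)$. Every pair consisting of a map that we have added and one of its edges occurs in one of these two roles. So the maps that we add form a matching.

It remains to bound it. Choose $H\geq1$ such that all the $\lambda^\pm(x)$ lie in $[1/H,H]$. We claim that each processed pair, with state $x$ and value $\lambda$, satisfies
\[|\lambda|/\lambda^+(x)\leq H\quad\text{and}\quad|\lambda|/\lambda^-(x)\geq H^{-2}.\]
At the start, and for the new pairs in cases (a) and (b), we have $|\lambda|=\lambda^+(x)$, and the claim holds. In case (c) the maps $A_1$, $A^+_{\alpha_1}$ and $A^-_{\alpha_1}$ are proportional. So the two ratios for $(A_1,e_2)$ are $|\lambda|/\lambda^+(y)$ and $|\lambda|/\lambda^-(y)$. If $|\lambda|\geq1$, the first is at most $|\lambda|/\lambda^+(x)$ and the second is at least $1/H$. If $|\lambda|<1$, the first is at most $H$ and the second is at least $|\lambda|/\lambda^-(x)$. The claim follows by induction, and so every $|\lambda|$ lies in $[H^{-3},H^2]$.
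\end{proof}

\begin{proof}[Proof of the Main Theorem]
The two conditions are equivalent by Propositions~\ref{prop:necessary} and~\ref{prop:sufficient}.

In Theorem~\ref{thm:finite} there are finitely many choices of $W$ and of the stars, and we can list them by Theorem~\ref{thm:slopes}. For each choice, the maps $A^\pm_\alpha$ depend on finitely many positive parameters $\xi_i$. The required inequalities hold automatically at pinned vertices. Elsewhere they have the form $\xi_i\leq r\xi_j$, with $r$ a known positive rational number. Such a system has a solution if and only if the product of the coefficients around each directed cycle is at least $1$. This is a finite check.

The last statement follows from Proposition~\ref{prop:tori}, since $G_{\phi^n}$ has finite index in $G_\phi$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Twisting Exponents as Invariants}
Let $u_1=a$, $u_2=b$ and $u_3=[a,b]$. For a triple $k$ of nonzero integers, let $G_k$ be the mapping torus of the automorphism $\phi_k\colon x_i\mapsto x_iu_i^{k_i}$ from the Introduction.

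\begin{theorem}\label{thm:example}
$G_k$ and $G_{k'}$ are quasi-isometric if and only if
\[\{|k_1/k_3|,\,|k_2/k_3|\}=\{|k'_1/k'_3|,\,|k'_2/k'_3|\}.\]
\end{theorem}

\begin{proof}
Put $z_i=x_iu_ix_i^{-1}$. Then $G_k$ is the multiple HNN extension of the group $\langle a,b,z_1,z_2,z_3\rangle\times\langle t\rangle$ given by
\[x_i^{-1}z_ix_i=u_i,\qquad x_i^{-1}tx_i=u_i^{k_i}t.\]
So there is one block vertex $v$, and there are three flat vertices $c_i$. At $c_i$ there is an edge $e_i$ for the word $u_i$ and an edge $d_i$ for the word $z_i$, with $\beta_{e_i}(t_{d_i})=k_i$.

The $z_i$--lines are cyclic factors, so they are flexible. The pattern generated by the $u_i$ in $\langle a,b\rangle$ is rigid, and its self-equivalences are close to isometries of the Cayley tree \cite[Section 6.2]{CM11}. Put $n_i=|k_i|\,|u_i|$, where $|u_i|$ is word length. If a matching contains a flat map $A$ from $c_i$ to $c'_j$, then $Ae_i=e'_j$ and $|\mu(A,e_i)|=|u_i|/|u_j|$. By \eqref{eq:mu}, $|\lambda(A,d_i)|=n_i/n'_j$.

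A nonempty set $S(v,v',\lambda)$ involves every $d_i$ and every $d'_j$. Hence $|\lambda|$ always equals $\kappa=\max n_i/\max n'_j$, and every flat map from $c_i$ to $c'_j$ in the matching has $n_i=\kappa n'_j$. An isometry of the rigid pattern takes the six lines through a vertex to the six lines through a vertex. So the multisets $\{n_1,n_2,n_3,n_3,n_3,n_3\}$ and $\kappa\{n'_1,n'_2,n'_3,n'_3,n'_3,n'_3\}$ agree. This gives $n_3=\kappa n'_3$ and $\{n_1,n_2\}=\kappa\{n'_1,n'_2\}$, as required.

Conversely, suppose $|k_i|=\kappa|k'_{\sigma(i)}|$ for all $i$, where $\sigma$ is a permutation that fixes $3$. Take all flat maps from $c_i$ to $c'_{\sigma(i)}$ whose two numbers $\lambda$ are $\pm\kappa$. Each of the sets $S(v,v',\pm\kappa)$ consists of all the matches $(e_i,e'_{\sigma(i)},\pm1)$ and $(d_i,d'_{\sigma(i)},\pm1)$. This set is a union of profiles of automorphisms that permute and invert the basis $a,b,z_1,z_2,z_3$. So we have a bounded matching.
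\end{proof}

\begin{remark}
The groups $G_k$ are admissible in the sense of Croke and Kleiner, and they differ only in their edge isomorphisms. A regluing theorem of Dao and Nguyen, in the form quoted in \cite[Theorem 2.3]{Ngu26}, says that such groups are always quasi-isometric. Theorem~\ref{thm:example} shows that this statement needs a further hypothesis.

This does not affect Nguyen's example \cite{Ngu26} of a group that is quasi-isometric to a free-by-cyclic group without being virtually free-by-cyclic. There the two gluings differ by a shear $w_e\mapsto w_et_e^{-1}$. For gluings that differ by shears, the identity maps of the spaces $V_c$ form a bounded matching. Proposition~\ref{prop:sufficient} then applies, since its proof does not use condition (5).
\end{remark}

\subsection{Matchings That Cannot Be Bounded}
The word `bounded' cannot be omitted from the Main Theorem. For $0<p<q$, let $G(p,q)$ be the mapping torus of
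\[a\mapsto a,\qquad b\mapsto ba^p,\qquad c\mapsto ca^q.\]
These groups are tubular, so they are also covered by \cite{Cas10}.

There is one block vertex, whose pattern is generated by the basis $a$, $bab^{-1}$, $cac^{-1}$ of its free group. All factors are cyclic, so a nonempty set of matches is admissible exactly when it involves every type of line on both sides. There is one flat vertex, with fibers $t_0=t$, $t_1=t+pa$ and $t_2=t+qa$. These satisfy
\[n_0t_0-n_1t_1+n_2t_2=0,\qquad(n_0,n_1,n_2)=(q-p,\,q,\,p).\]
For any two of these groups, the set of all flat maps is a matching.

A flat map that induces the bijection $\sigma$ has $|\lambda|$ proportional to $n'_{\sigma(i)}/n_i$ at the $i$-th edge. Put $r=\max n_i/\min n_i=q/\min(p,q-p)$, and suppose $r>r'$. Any value of $\lambda$ in a matching occurs at the edge with the largest $n_i$. At the edge with the smallest $n_i$, the same flat map has $|\lambda|$ larger by a factor of at least $r/r'$. So no matching is bounded.

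If $r=r'$, then the two triples are proportional after possibly exchanging $n_0$ and $n_2$. In that case there is a flat map with every $\lambda=1$, and it is a matching by itself. Thus $G(p,q)$ and $G(p',q')$ are quasi-isometric if and only if $r=r'$.

\end{document}
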